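# A Tight Bound on the Price of Stability for Undirected Network Design

Claude

*Autonomous unpublished manuscript*

## Abstract

In a *network design game*, each of $n$ players connects two terminals by a path, and the cost of an edge is split evenly among its users. The price of stability compares the cheapest Nash equilibrium with the cheapest Steiner forest. Its value on undirected graphs has been open since Anshelevich et al. introduced these games in 2004. The best known bounds are $348/155$ from below and $O((\log\log n)^2)$ from above.

We show that the price of stability is $\Theta(\log\log n)$. In particular, it is not bounded by a constant.

The lower bound views equilibria as the local optima of Rosenthal's potential. We add players who supply new moves and a correction to the potential, so that every local optimum other than the global one disappears. These players serve many copies of the game, which makes their own cost negligible.

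It then remains to find out how expensive the global optimum of the potential can be. A recursive construction and a rerouting argument give matching bounds.

## 1 Introduction

A network design game is a Steiner Forest instance in which every terminal pair belongs to a selfish player. Each player picks a path between her terminals and pays an equal share of each edge on it. The *price of stability* of the game is the cost of its cheapest pure Nash equilibrium, divided by the cost $\mathrm{OPT}$ of an optimal Steiner forest.

Anshelevich et al. [ADK+08] proved that this ratio is at most the harmonic number $H(n)$, and that this is tight on directed graphs. They left the undirected case open. There, the best lower bound is the constant $348/155$ of Bilò et al. [BCFM13]. The upper bound stayed logarithmic until Mamageishvili [Mam26] recently reduced it to $O((\log\log n)^2)$. We close the gap.

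**Theorem 1.** *The worst-case price of stability of undirected network design games with $n$ players is $\Theta(\log\log n)$.*

The upper bounds just mentioned analyze one particular equilibrium, the minimizer of Rosenthal's potential. This can be wasteful. In broadcast games the minimizer may cost $\Omega(\sqrt{\log\log n})\cdot\mathrm{OPT}$ [KM13], although some equilibrium always costs $O(\mathrm{OPT})$ [BFM20]. Our results show that for arbitrary terminal pairs, analyzing the minimizer loses only a constant factor in the worst case.

### 1.1 Our Techniques

A lower bound must rule out *every* cheap equilibrium. This is hard because heavily used edges cost each user very little, so a cheap network tends to be stable.

Our construction resembles the Steiner Forest algorithm of Groß et al. [GGK+18]. They remove unwanted local optima by designing the moves and the potential together. Some of their moves only add edges, and a correction term in the potential makes these moves improving. We need to remove the *cheap* local optima. Since we cannot change the rules of the game, both the moves and the correction must come from additional players. We call these players *helpers*, and together they form the *catalyst*.

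**The Moves.** Suppose two players share an edge of cost $1$, and a parallel edge of cost $0.9$ is empty. This is an equilibrium, but it breaks if a helper steps onto the empty edge. Our new moves are of this kind: they add load to edges. When all edges carry a large extra load, the original players face nearly fixed prices. We can choose these prices so that they all take their paths in the potential minimizer $\mathcal B$.

**The Potential.** The helpers should come when the state differs from $\mathcal B$, and they should leave afterwards. We give them a common dial $s\in[0,1]$ that controls the extra load. Informally, they turn Rosenthal's potential $\Phi$ into
$$(1-s)\,\Phi+s\,g,$$
where $g$ lies between the smallest and the second-smallest value of $\Phi$. In any state other than $\mathcal B$, turning the dial up is improving, and at $s=1$ the players move to $\mathcal B$. In state $\mathcal B$, turning it down is improving. At $s=0$ the helpers are free to visit another copy of the game.

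**The Proof.** We first analyze an ideal game, in which helpers are restricted to prescribed paths. We then realize it in an undirected graph, where nothing prevents players from using each other's edges. For this reason the dial is a chain of many players: when every cycle is spread over four of them, none gains by going around it.

**The Minimizer.** We construct a game whose potential minimizer costs $\Omega(\log\log n)\cdot\mathrm{OPT}$. For the matching upper bound, we reroute along a random spanning tree of low congestion. Only the lightly loaded edges of each path are replaced, so the potential on very heavily loaded edges barely increases.

### 1.2 Related Work

For arbitrary terminal pairs, the bound $H(n)$ was improved in lower-order terms in [DFKM12, MMM14]. In *multicast* games all players have the same sink. Here Li [Li09] proved $O(\log n/\log\log n)$, and Mamageishvili [Mam26] proved $O(\log\log n)$. Constant bounds are known for *broadcast* games, where every vertex hosts a player [BFM20] (following [FKL+06, LL13]), and for quasi-bipartite multicast games [FHP16]. Theorem 7 below shows that the multicast bound of [Mam26] is tight for potential minimizers. Our catalyst needs many sinks, so the price of stability of multicast games remains open.

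The closest earlier lower bound is that of Kawase and Makino [KM13], which concerns only the potential minimizer. Our upper bound follows the scheme of [Mam26], with one comparison per load threshold. The rerouting is different and uses Räcke's trees [Räc08, AF09].

Several other ingredients have precedents. Outside options of size about $1/k$ appear in the directed example of [ADK+08]. Grids whose crossings encode pairwise interactions come from PLS-hardness proofs [ARV08]; see [Syr10] for such proofs in cost-sharing games. Flattening a potential and then restoring it recalls simulated annealing [KGV83]. Our recursive game combines halving in the style of [IW91] with group sizes that mimic priority Steiner trees [CNS04].

## 2 Preliminaries

A game consists of an undirected multigraph $G=(V,E)$ with costs $c_e>0$, and $n$ players, each with two distinct terminals. We also call costs lengths. Edges of length zero are always contracted.

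A *state* $\mathcal A$ gives each player a simple path between her terminals. The *load* $x_e$ is the number of paths containing $e$, and each of these players pays $c_e/x_e$ for it. The cost $c(\mathcal A)$ is the total length of the used edges. A state is an *equilibrium* if no player can lower her payment by changing her path.

Let $H(x)=\sum_{h=1}^x 1/h$. Rosenthal's potential [Ros73] is
$$\Phi(\mathcal A)=\Phi(x)=\sum_e c_eH(x_e).$$
When one player moves, $\Phi$ changes exactly as her payment does. So a minimizer of $\Phi$ is an equilibrium, and it costs at most $H(n)\cdot\mathrm{OPT}$. We use that $H$ is subadditive, that $H(x)/x$ is non-increasing, and that $H(x+y)-H(x)\le\ln(1+y/x)$.

**Lemma 2.** *Suppose two paths of a state contain vertices $u,v$, and their $u$–$v$ subpaths $Q_1,Q_2$ differ. Then one of the two players has a move that lowers $\Phi$ by at least $\min_e c_e/(4n^2)$.*

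*Proof.* If the first player replaces $Q_1$ by $Q_2$ and removes cycles, then $\Phi$ changes by at most
$$\sum_{e\in Q_2\setminus Q_1}\frac{c_e}{x_e+1}-\sum_{e\in Q_1\setminus Q_2}\frac{c_e}{x_e}.$$
Adding the symmetric bound for the second player gives $-\sum_{e\in Q_1\triangle Q_2}c_e/(x_e(x_e+1))$. ∎

**Definition 3.** Let $S\ge100$ be an integer. A game is *$S$-isolated*, with *ground state* $\mathcal B$, if

- $n+2\le S$, $\;c(E)\le S$, and $c_e\ge1$ for all $e$; and
- $\Phi(\mathcal A)\ge\Phi(\mathcal B)+1/S$ for every state $\mathcal A\ne\mathcal B$.

We write $b$ for the load vector of $\mathcal B$.

## 3 The Catalyst

Fix an $S$-isolated game. We define the *ideal game*, using the parameters
$$K=S^5,\quad \Delta=S^{-15},\quad R=S^{20},\quad \rho=1/R,\quad \theta=1-(S+2)\Delta,\quad K_e=K(b_e+1),$$
$$M=4R\sum_eK_e-1,\quad T=M^6,\quad \kappa=\frac1{M^2T},\quad g=\Phi(b)+\frac1{2S}.$$
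For $0\le t\le T$ let
$$\sigma(t)=4S^4\cdot\big|[0,t/T]\setminus[3S\Delta,\,1-3S\Delta]\big|,$$
where $|\cdot|$ denotes length. Note that $K_e\le S^6$, $\;M\ge R$, $\;g\le S^2$ and $\sigma(T)=24S^{-10}\le S^{-9}$.

**Sites.** There are $N$ disjoint copies of the game, called *sites*. Their players are the *residents*. In each site, every edge $e$ is replaced by a path. This path consists of a *sensor* of length $\sigma(T)$, followed by $R$ *segments* of length $\ell_e=c_e/R$.

There is one set of helpers for all sites. Each helper either stays *at home*, at cost $0$, or goes to one site. Helpers are loaders or dials.

**Loaders.** For every edge $e$ there are loaders $a=(e,i)$ with $1\le i\le RK_e$. Loader $a$ has *rank* $k=\lceil i/R\rceil$ and is assigned segment number $i\bmod R$ of $e$. So each segment has one loader of each rank $1,\dots,K_e$.

A loader earns a reward that rises with a time parameter $s$. For $1\le h\le S$ put
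$$u_{a,h}=\frac{\ell_e}{k+h-1}-\frac{\ell_e}{k+h},\qquad U_{e,h}=\sum_{i=1}^{RK_e}u_{(e,i),h}=\frac{c_e}{h}-\frac{c_e}{h+K_e},$$
$$r_{a,h}=\frac{\theta}{U_{e,h}}\sum_{i'\le i}u_{(e,i'),h}+(S+2-h)\Delta .$$
The reward rises by $u_{a,h}$ during the *window* $I_{a,h}=[r_{a,h}-\Delta,\,r_{a,h}]$. Precisely, let $\eta=\frac{\rho}{2\Delta}\min_{a,h}u_{a,h}$, and for real $s$ define
$$p_a(s)=\frac{\ell_e}{k+S}+\eta+\sum_{h=1}^Su_{a,h}\frac{|I_{a,h}\cap(-\infty,s]|}{\Delta}.$$

**Dials.** The dials are numbered $0,\dots,M$, and dial $0$ is the *leader*. A dial that goes to a site also picks a setting in $\{1,\dots,T\}$. The leader picks an edge of $G$ as well. Fix a bijection $a\mapsto j(a)$ from the loaders to the dials $3,7,\dots,M$.

**Costs.** Consider one site. Let $x$ be the load vector of its residents. Let $t_j$ be the setting of dial $j$, with $t_j=0$ if it is absent from this site. Let $y_a\in\{0,1\}$ indicate whether loader $a$ is present. The correction to the potential is
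$$\Psi=\frac\kappa2\sum_{j=1}^M(t_j-t_{j-1})^2+2\kappa\sum_{j=1}^Mt_j+\frac{g\,t_0}{T}-\sum_ay_a\,p_a(t_{j(a)}/T).$$
The players at the site pay as follows.

- A resident picks a path in her own site and pays her fair share of it.
- A loader $a$ uses its segment. It pays its fair share minus $p_a(t_{j(a)}/T)$.
- A dial $j$ pays $\Psi-\Psi|_{t_j=0}$.
- The leader, having picked $e$, also uses the first $\sigma(t_0)$ units of the sensor of $e$. For this it pays an additional $\sigma(t_0)\gamma_e$, where
$$\gamma_e=\frac1{x_e+1}-\frac1{b_e+3/2}.$$

Helpers count toward the loads when fair shares are computed.

## 4 In Which Only the Global Optimum Survives

The catalyst gives the following reduction.

**Theorem 4.** *For every $S$-isolated game with ground state $\mathcal B$, there is an undirected network design game with $S^{O(1)}$ players whose price of stability is at least $(1-2/S)\,c(\mathcal B)/\mathrm{OPT}$.*

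The first step concerns the ideal game.

**Proposition 5.** *In every equilibrium of the ideal game, all helpers are at home, and $x=b$ at every site.*

Here is a summary of the argument. The quadratic terms of $\Psi$ keep all dials at one site and at nearly equal settings. A loader of $e$ that is passing through window $h$ is present, roughly speaking, exactly when $h\le x_e$. The windows are timed so that the rewards in window $h$ rise at a total rate of about $c_e/h$. Hence the loaders pull the dials up with a force of about $\Phi(x)$, against the constant force $g$. Near the two ends of the range this estimate fails, and the sensor decides the direction instead. The proof is in §6.

The second step removes the restrictions on the players.

**Proposition 6.** *For every $N$ there is an undirected network design game that contains the $N$ sites, has the same players as the ideal game, and satisfies the following.*

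1. *Each of its equilibria gives an equilibrium of the ideal game with the same resident paths.*
2. *It has a state of cost at most $N(\mathrm{OPT}+1/S)+C$, where $C=S^{O(1)}$ does not depend on $N$.*

This is proved in §7.

*Proof of Theorem 4.* Take $N=\lceil SC\rceil$. By the two propositions, every equilibrium costs at least $N\,c(\mathcal B)$, while some state costs at most $N(\mathrm{OPT}+2/S)$. The claim follows since $\mathrm{OPT}\ge1$. ∎

## 5 In Which the Global Optimum Is Expensive

We need two bounds on the cost of the potential minimizer. Both are proved in §8.

**Theorem 7.** *For every integer $D\ge20$ there is a multicast game with $n\le2^{2^{3D}}$ players that is $4n^2$-isolated, and whose ground state costs at least $(D/14)\cdot\mathrm{OPT}$.*

**Theorem 8.** *In every undirected game with $n$ players, every minimizer of $\Phi$ costs $O(\log\log n)\cdot\mathrm{OPT}$.*

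In Theorem 7, all terminals lie on one short line, and the groups of players shrink rapidly as the line is halved. Each group takes its shortest connection to the larger groups, whatever this means for the smaller ones. These connections avoid the line, so its length is paid for again and again.

For Theorem 8, we show that the edges of load at most $k$ contribute $O(\log k+\log\log n)\cdot\mathrm{OPT}$ to the potential. Those of polylogarithmic load therefore cost $O(\log\log n)\cdot\mathrm{OPT}$. Each squaring of the load threshold then adds $O(\mathrm{OPT})$.

*Proof of Theorem 1.* The upper bound follows from Theorem 8. Theorems 7 and 4 give games with $2^{O(2^{3D})}$ players and price of stability $\Omega(D)$. Given a large $n$, choose $D=\Theta(\log\log n)$ so that this game has at most $n$ players. Put the remaining players on a separate edge of negligible cost. ∎

## 6 Proofs: Equilibria of the Ideal Game

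We first record the properties of the rewards.

**Lemma 9.** *Let $a=(e,i)$ have rank $k$.*

1. *The number $r_{a,h}$ increases with $i$, and $r_{a,h+1}\le r_{a,h}-\Delta$. All windows lie in $[\Delta,1-\Delta]$.*
2. *The function $p_a$ is non-decreasing and has slope at most $1$.*
3. *For $0\le z<S$ we have $p_a(r_{a,z+1}-\rho)<\ell_e/(k+z)<p_a(r_{a,z+1})$.*

*Proof.* The ratio $u_{a,h+1}/u_{a,h}=(k+h-1)/(k+h+1)$ is non-decreasing in $i$. So the first $i$ terms make up no larger a fraction of $U_{e,h+1}$ than of $U_{e,h}$. This gives $r_{a,h+1}\le r_{a,h}-\Delta$. The rest of (1) is immediate.

The windows of $a$ thus have disjoint interiors, and the slope is at most $\ell_e/\Delta\le1$. At time $r_{a,z+1}$, the windows $S,\dots,z+1$ are complete and the others have contributed nothing. So the reward is $\ell_e/(k+z)+\eta$. During the preceding time $\rho$ it rose by $u_{a,z+1}\rho/\Delta>\eta$. ∎

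For the rest of this section, fix an equilibrium of the ideal game.

### 6.1 The Dials Move Together

Consider a site. Put $d_j=t_j-t_{j-1}$ for $1\le j\le M$, and $d_{M+1}=0$. If $j=j(a)$, let
$$f_j^\pm=y_a\,T\,\big|p_a((t_j\pm1)/T)-p_a(t_j/T)\big|\in[0,1].$$
For all other $j$, let $f_j^\pm=0$. The *forces* are $F^\pm=\sum_jf_j^\pm$, and the *time* of the site is $s=t_0/T$. Call the site *open* if no helper is at another site.

**Lemma 10.** *A site without the leader contains no helper. At an open site, all numbers $t_j/T$ and $(t_j\pm1)/T$ lie in $[s-\rho,s+\rho]$, and*
$$M^2F^+-3M\le d_1\le M^2F^-.$$

*Proof.* Let $j\ge1$. If $t_j\ge1$, then dial $j$ can lower its setting by one, where setting $0$ means going home. This does not decrease $\Psi$. Expanding the squares gives
$$d_j-d_{j+1}\le M^2f_j^--1.\tag{1}$$
If $t_j=0$, then $d_j-d_{j+1}\le0$. So $d_j-d_{j+1}\le M^2f_j^-$ in both cases. Summing gives $d_1\le M^2F^-$, and $d_j\le M^3$ for all $j$.

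Suppose $t_0=0$. Then $t_j\le M^4<\Delta T$ for all $j$, so every $f_j^-$ vanishes. If some dial were present, one with the largest setting would have $d_j-d_{j+1}\ge0$, contradicting (1).

Next suppose that a loader is present while $t_0=0$. Take the present loader $a$ of largest rank $k$ on its segment. Its share is at least $\ell_e/(x_e+k)$, which exceeds $p_a(0)$ by Lemma 9. It would go home. This proves the first claim.

At an open site, every dial $j\ge1$ with $t_j<T$ can raise its setting by one. Hence
$$d_j-d_{j+1}\ge M^2f_j^+-3.$$
This also holds if $t_j=T$, since then the left side is non-negative and $f_j^+=0$. Summing gives $d_1\ge M^2F^+-3M$, and $d_j\ge-3M$ for all $j$. Thus $|t_j-t_0|\le M^4\le\rho T-1$. ∎

### 6.2 The Loaders Measure the Potential

For a loader $a$ of edge $e$, write $\omega_a=r_{a,x_e+1}$.

**Lemma 11.** *At an open site, a loader $a$ is present if $\omega_a\le s-\rho$, and absent if $\omega_a\ge s+2\rho$.*

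*Proof.* Fix a segment of $e$. Among its loaders, $\omega_a$ increases with the rank.

Let $a$ be the absent loader of least rank $k$, if there is one. It is at home, and its share at the site would be at most $\ell_e/(x_e+k)$. So its reward is at most this value. Lemma 9 gives $t_{j(a)}/T<\omega_a$, and hence $\omega_a>s-\rho$.

Now let $a$ be the present loader of largest rank $k$, if there is one. Its share is at least $\ell_e/(x_e+k)$, so its reward is at least this value. Lemma 9 gives $t_{j(a)}/T>\omega_a-\rho$, and hence $\omega_a<s+2\rho$. ∎

Call $s$ *central* if $2S\Delta\le s\le1-2S\Delta$.

**Lemma 12.** *At an open site, $0\le F^\pm\le S^2$. If $s$ is central, then $|F^\pm-\Phi(x)|\le1/(8S)$.*

*Proof.* Fix the sign. Let $w_{a,h}$ be the fraction of the interval between $t_{j(a)}/T$ and $(t_{j(a)}\pm1)/T$ that lies in $I_{a,h}$. Then $F^\pm=\sum_{e,h}F_{e,h}$, where
$$F_{e,h}=\frac1\Delta\sum_{a\text{ loader of }e}y_a\,w_{a,h}\,u_{a,h}.$$

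Fix $e$ and $h$, and put mass $u_{a,h}\le\ell_e$ at the point $r_{a,h}$. The gap before this point is $\theta u_{a,h}/U_{e,h}$. So an interval of length $L$ has mass at most $LU_{e,h}/\theta+\ell_e$. If it lies in $[(S+1)\Delta,\,1-S\Delta]$, it has mass at least $LU_{e,h}/\theta-\ell_e$. We apply this three times.

- For any $h$, a nonzero term needs $r_{a,h}\in[s-\rho,\,s+\Delta+\rho]$.
- Let $h\le x_e$ and $r_{a,h}\in[s+\rho,\,s+\Delta-\rho]$. Then $w_{a,h}=1$. Also $\omega_a\le r_{a,h}-\Delta\le s-\rho$, so $y_a=1$. The lower bound on the mass applies if $s$ is central.
- Let $h>x_e$. Then $r_{a,h}\le\omega_a$, so a nonzero term needs $r_{a,h}\in[s-\rho,\,s+2\rho]$.

We have $U_{e,h}\le c_e$, $\;\theta\ge1/2$ and $\ell_e=\rho c_e$. So for central $s$, the value $F_{e,h}$ is within $7c_e\rho/\Delta=7c_eS^{-5}$ of $U_{e,h}/\theta$ if $h\le x_e$, and of $0$ otherwise. Moreover $|U_{e,h}/\theta-c_e/h|\le2c_eS^{-5}$. Summing over $e$ and $h$ gives
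$$|F^\pm-\Phi(x)|\le9S^{-3}\le1/(8S).$$
For arbitrary $s$, the first item alone gives $F^\pm\le c(E)H(S)+1\le S^2$. ∎

### 6.3 Wrapping Up

**Lemma 13.** *If all loaders are at a site, then its residents play $\mathcal B$.*

*Proof.* Give edge $e$ the weight $c_e/K_e$. Let $B$ be a resident's path in $\mathcal B$, and let $Q\ne B$ be another path between her terminals. Since $\mathcal B$ is an equilibrium of the original game,
$$\sum_{e\in Q\setminus B}\frac{c_e}{b_e+1}\ge\sum_{e\in B\setminus Q}\frac{c_e}{b_e}.$$
The set $B\setminus Q$ is nonempty. So the weight of $Q$ exceeds that of $B$ by at least
$$\frac1K\sum_{e\in B\setminus Q}\frac{c_e}{b_e(b_e+1)}\ge S^{-7}.$$
Whatever the other residents do, her payment for using $e$ lies between $c_e/(K_e+n)$ and $c_e/K_e+\sigma(T)$. So her payment for any path is within $S^2/K^2+S\sigma(T)\le2S^{-8}$ of its weight. Hence $B$ is her unique best response. ∎

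*Proof of Proposition 5.* By Lemma 10, the leader's site is open, and all sites are open if the leader is at home. So it suffices to show that every open site has $x=b$ and $t_0=0$.

For a step of $t_0$ by one, let $\sigma'\ge0$ be $T$ times the absolute change in $\sigma(t_0)$. If $s$ is not central, then $\sigma'=4S^4$.

*Suppose $x\ne b$.* If $t_0=T$, then all loaders are present by Lemma 11, which contradicts Lemma 13. So $t_0<T$.

Some edge has $x_e>b_e$, since otherwise $\Phi(x)<\Phi(b)$. This edge has $\gamma_e\le-1/(2S^2)$. If the leader is present, it has picked an edge minimizing $\gamma_e$, because $\sigma(t_0)>0$. If it is at home, it may pick such an edge. Let it raise $t_0$ by one. By Lemma 10, $T$ times the change in its cost is
$$-\frac{d_1-1/2}{M^2}+g+\gamma_e\sigma'\;\le\;-F^++\frac4M+g+\gamma_e\sigma'.$$
If $s$ is central, then $F^+\ge\Phi(b)+7/(8S)$ by Lemma 12, so this is negative. Otherwise it is at most $4/M+S^2-2S^2<0$. In both cases the leader has an improving move, a contradiction.

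*Suppose $x=b$ and $t_0\ge1$.* Now $\gamma_e\ge1/(2S^2)$ for every edge. Let the leader lower $t_0$ by one. Then $T$ times the change in its cost is
$$\frac{d_1+1/2}{M^2}-g-\gamma_e\sigma'\;\le\;F^-+\frac1M-g-\gamma_e\sigma'.$$
If $s$ is central, then $F^-\le\Phi(b)+1/(8S)$, so this is negative. Otherwise it is at most $S^2+1/M-2S^2<0$. This is again a contradiction. ∎

## 7 Proofs: The Ideal Game as a Network

### 7.1 The Construction

We extend each site by junctions and cables, and then attach the helpers by wires. We call the subdivided graph $G$ inside a site its *copy*. Let $Y=10T^2$ and $X=10TY$. Let $P$ be $n$ plus the number of helpers.

**Junctions.** Each site gets junctions $1,\dots,M+1$. A junction is a grid with rows $1,\dots,T$ and columns $0,\dots,T$. Each row shares one *crossing edge* with each column.

- A row is a path of $T+2$ *horizontal* edges of length $X$, alternating with its $T+1$ crossing edges in column order.
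- A column is a path of $T+1$ *vertical* edges of length $Y$, alternating with its $T$ crossing edges in row order.

In junction $j\le M$, the crossing of row $t$ with column $t'\ge1$ has length $2\kappa tt'$. If $4$ divides $j$, then $j-1=j(a)$ for a loader $a$. In this case, the crossing of row $t$ with column $0$ has length $2(p_a(t/T)-p_a(0))$, and we identify the top of column $0$ with the last vertex of the segment of $a$. All other crossings have length $0$.

Every crossing has length at most $2T$. So a column is shorter than $X/3$, and the crossings of a row have total length less than $Y/2$.

**Cables and tracks.** For $1\le j\le M$ and $1\le t\le T$, a *cable* joins the top of column $t$ in junction $j$ to the left end of row $t$ in junction $j+1$. These cables form *layer* $j$. Layer $0$ has a cable for each pair $(e,t)$. It joins the point at distance $\sigma(t)$ along the sensor of $e$, which we make a vertex, to the left end of row $t$ in junction $1$.

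Each ideal strategy of a helper at the site now has a *track*.

- Dial $j\ge1$ with setting $t$ goes up column $t$ of junction $j$, along the cable, and along row $t$ of junction $j+1$.
- The leader with choice $(e,t)$ goes along the first $\sigma(t)$ units of the sensor of $e$, the cable, and row $t$ of junction $1$.
- A loader goes along its segment and down its column $0$.

Let $Q$ be twice the total length of a site without its cables, and let $Z=20PQ$. Let $V_j(t)\in[0,T]$ be the value of $\Psi$ when $t_j=t$ and no other helper is present. We choose the cable lengths so that the track of dial $j\ge1$ has length $Z+V_j(t)$. For the leader, cable and row together get length $Z+V_0(t)-\sigma(t)/(b_e+3/2)$. All cable lengths then lie in $[Z-Q,Z+Q]$.

**Homes and wires.** Each helper gets a separate *home edge*. Its length is $Z$ for a dial. For a loader $a$, it is the length of its column plus $p_a(0)$, which is at most $Z$.

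Each helper also gets two new vertices as its terminals. *Wires* of length $W=10P^2Z$ join its source to one end of its home edge and to the starts of its tracks in all sites. Wires likewise join its sink to the other end of the home edge and to the ends of its tracks. The source of the leader is joined to *every* original vertex of $G$ in every site.

### 7.2 Equilibria Follow the Tracks

Fix an equilibrium of this network game.

**Lemma 14.** *Every resident stays in her site. Every helper uses exactly two wires, both alone. Between them it uses its home edge or stays in one site.*

*Proof.* Let $P'\le P$ be the number of helpers, and let $w$ be the number of used wires. A helper pays at most $2W+Z$, since it can go home. A resident pays at most $2S$, since she can stay in her copy.

A resident who uses a wire uses one that is incident to her site. So at most $wn$ residents use wires. The used wires are fully paid for, and hence
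$$wW\le P'(2W+Z)+2Swn.$$
As $W>P'Z+2Sn(2P'+1)$, this forces $w\le2P'$.

Each of the $2P'$ helper terminals meets a used wire, and each wire meets only one of them. So every helper terminal is a leaf of the used network, and no path passes through it. ∎

**Lemma 15.** *Residents and loaders use no cable. A dial $j$ at a site uses exactly one cable, which lies in layer $j$.*

*Proof.* Deleting the cables splits a site into connected *parts*. The *core* consists of the copy and the junctions whose number is divisible by $4$. Every other junction is a part of its own.

No path returns to a part after leaving it. Such an excursion would cost at least $(Z-Q)/P>Q$, and it could be replaced inside the part at cost at most $Q$. Residents and loaders start and end in the core, so they use no cable.

Contract the parts. Layers $4i,\dots,4i+3$ then form a cycle of length four through the core, with parallel edges. Different cycles meet only in the core. So dial $j$ either crosses layer $j$ alone, or *goes around* through the other three layers of its cycle. Only the four dials of a cycle use its cables.

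If exactly one of these dials goes around, it pays at least $3(Z-Q)/2>Z$ for cables and would rather go home. If two of them, $j$ and $j'$, go around, then $j$ pays at least $3(Z-Q)/4$ for cables. It could instead share the cable of layer $j$ that $j'$ uses. It would then pay at most $(Z+Q)/2+2Q$ inside the site, which is less. ∎

**Lemma 16.** *Every helper at a site follows one of its tracks.*

*Proof.* *Junctions.* Apart from cables, a junction meets the rest of its site in at most one vertex. By Lemma 15, junction $j$ therefore has at most three users. Dial $j-1$ goes from the left end of a row to the right end of a row. Dial $j$ and possibly a loader each go between the top of a column and the bottom of a column.

A horizontal edge would cost either of the latter two at least $X/3$, which is more than the whole column. So each of them stays in one column.

Dial $j-1$ needs at least $T+2$ horizontal edges and pays for them alone. A vertical edge would cost it at least $Y/2$, which is more than all crossings of its row. So it stays in one row.

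*Loaders in the copy.* A loader of $e$ uses either its own segment, or all the other $R-1$ segments of $e$. Every other player uses all segments of $e$ or none. Hence the loads on two segments of $e$ differ by at most $2K_e$.

Suppose a loader avoids its own segment, which has load $L$. It pays at least $(R-1)\ell_e/(L+2K_e)$ in the copy. Since $R-1>2K_e$, this exceeds the price $\ell_e/(L+1)$ of its own segment, a contradiction.

*The leader in the copy.* The leader can start at any original vertex, so it visits only one. It reaches its cable either along the initial part of a sensor, or through all segments of that sensor's edge $e$. The second option costs at least $c_e/(K_e+n+1)>\sigma(T)$, so it takes the first. ∎

### 7.3 Wrapping Up

*Proof of Proposition 6.* Consider any state in which residents stay in their copies and each helper uses a track or its home edge. Residents then pay their ideal costs.

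A shared crossing saves each of its two users half of its length. So dial $j\ge1$ on a track pays
$$2W+Z+V_j(t_j)-\kappa t_j(t_{j-1}+t_{j+1})-y_a\big(p_a(t_j/T)-p_a(0)\big).$$
Here $t_{M+1}=0$, and the last term occurs only if $j=j(a)$. This equals $2W+Z$ plus its ideal cost. The same holds for the leader, with $t_{-1}=0$ and the additional term $\sigma(t_0)\gamma_e$.

A loader on its track pays $2W$, its share of the segment, and the length of its column, less $p_a(t_{j(a)}/T)-p_a(0)$.

Thus every helper pays its ideal cost plus the fixed price of its home route. By Lemmas 14–16, every equilibrium is a state of this kind. All ideal deviations are available in the network, so (1) follows.

For (2), send all helpers home and use an optimal forest in each copy. This costs at most $N(\mathrm{OPT}+S\sigma(T))+P(2W+Z)$. ∎

## 8 Proofs: Bounds on the Cost of the Potential Minimizer

The notation of §§3, 6 and 7 is not needed in this section.

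### 8.1 The Lower Bound

**Blocks.** We place vertices on the real line, and the length of an edge is the distance between its ends. Distinct vertices may have the same position. Let $\delta_k=2^{-k-2}$.

A *block* has a *type* $k\ge0$, a *height* $h$, and three boundary vertices: a *near end* $u$, a *far end* $v$, and a *port* $p$. We measure positions from $u$ toward $v$. Then $v$ is at $2\lambda$, where $\lambda$ is the *radius* of the block, and $p$ is at $\delta_k\lambda$.

If $h\le D$, the only edge of the block is $uv$. Otherwise the block is *proper* and consists of the following.

- Three new vertices: $m$ at $\lambda$, $\;q$ at $(1+\delta_{k+1}/2)\lambda$, and $q'$ at $7\lambda/8$.
- The path $m,q,q',p$, called the *mast*. Its length is $(1-\delta_{k+1})\lambda\ge7\lambda/8$.
- A *group* of $2^{2^h}$ players with source $m$.
- Two child blocks of radius $\lambda/2$ and height $h-k-5$, both with near end $m$. One has far end $v$, port $q$ and type $k+1$. The other has far end $u$, port $q'$ and type $0$.

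The game is a block of type $0$, height $2D$ and radius $\lambda_0=2^{D+4}$. After fixing the edge lengths, we identify its three boundary vertices to form the common sink. The masts form a tree. In state $\mathcal B$, every player follows this tree to the sink.

A proper block has depth less than $D/5$, and its type is at most its depth. So there are at most $2^D$ groups, and all edges have length at least $1$. Also $2^{2^{2D}}\le n\le2^{2^{3D}}$ and $c(E)\le(D+2)\lambda_0\le n$. The edges of the non-proper blocks connect all sources to the sink, so $\mathrm{OPT}\le2\lambda_0$.

**Lemma 17.** *In a proper block, consider a path that starts at $m$ and stops at its first boundary vertex. If it is not the mast, its length is at least $\lambda$.*

*Proof.* If the path ends at $u$ or $v$, this follows from the positions. Otherwise it ends with the edge $q'p$, which has length at least $5\lambda/8$. Since it is not the mast, it crosses a child block from $m$ to the child's port.

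In any block of radius $\lambda'$, a path from the near end to the port must pass through that block's vertex $q'$. So it has length at least $(7/8+5/8)\lambda'$. With $\lambda'=\lambda/2$, our path has length at least $3\lambda/4+5\lambda/8>\lambda$. ∎

**Lemma 18.** *For every state $\mathcal A\ne\mathcal B$, some state has potential at most $\Phi(\mathcal A)-1/(4n^2)$.*

*Proof.* By Lemma 2, we may assume that any two paths that meet stay together until the sink. In particular, each group uses a single path.

Take a proper block of least depth whose group deviates from $\mathcal B$. Let $\mu=2^{2^h}$ be the size of this group, and let $\mu'$ be the number of players in its descendant blocks.

Each boundary vertex is the sink or lies on the path of an ancestor's group. These paths use only ancestors' masts. So a path that reaches a boundary vertex uses no edge of the block afterwards. This has two consequences.

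- Only the group and its descendants use edges of the block.
- The group does not begin with its mast, since it would then follow its path in $\mathcal B$.

By Lemma 17, removing the group lowers $\Phi$ by at least $\lambda(H(\mu)-H(\mu'))$. Now put it back on its path in $\mathcal B$. On its own mast, $\Phi$ rises by at most $(1-\delta_{k+1})\lambda H(\mu)$. The mast of the $i$-th ancestor has length at most $2^i\lambda$ and load at least $\mu^{32^i}$. So the rise on the ancestors' masts is at most $\sum_{i\ge1}2^i\lambda\,\mu^{1-32^i}\le\lambda$.

The net decrease is at least $\lambda(\delta_{k+1}H(\mu)-H(\mu')-1)$. Here $\delta_{k+1}H(\mu)\ge2^{h-k-4}$. Since $\mu'\le2^D\cdot2^{2^{h-k-5}}$, we have $H(\mu')\le1+D+2^{h-k-5}$. Finally $h-k\ge4D/5$, so the decrease is at least $\lambda(2^{4D/5-5}-D-2)\ge1$. ∎

*Proof of Theorem 7.* By Lemma 18, $\mathcal B$ is the only minimizer of $\Phi$, and all other states have potential at least $\Phi(\mathcal B)+1/(4n^2)$. So the game is $4n^2$-isolated.

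We claim that the masts inside any block have total length at least $\frac{7\lambda}{48}(h-D-2k)$. This is trivial if $h\le D$. Otherwise let $h'=h-k-5$. By induction, the total is at least
$$\frac{7\lambda}8+\frac{7\lambda}{96}\Big((h'-D-2k-2)+(h'-D)\Big)=\frac{7\lambda}{48}(h-D-2k).$$
Hence $c(\mathcal B)\ge7\lambda_0D/48\ge(D/14)\cdot\mathrm{OPT}$. ∎

### 8.2 The Upper Bound

Consider a multigraph with capacities $w_e>0$ and a spanning tree. For a tree edge $e$, let $L_e$ be the total capacity of the edges crossing its fundamental cut, including $e$ itself. For all other edges, let $L_e=0$. The following fact combines the low-stretch spanning trees of [EEST08] with Räcke's equivalence between stretch and congestion [Räc08], in the form given in [AF09].

**Fact 19.** *Every connected capacitated multigraph on $\nu$ vertices has a distribution over spanning trees with $\mathbb E[L_e]\le O(\log^3\nu)\cdot w_e$ for every edge $e$.*

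Let $\mathcal A$ minimize $\Phi$, and let $x$ be its load vector. The sums below range over the edges that $\mathcal A$ uses.

**Lemma 20.** *There is $\alpha=O(\log^3n)$ such that, for every integer $k\ge1$ and every $\beta>1$,*
$$\sum_{x_e\le k/\beta}c_e\Big(H(x_e)-\frac{\alpha H(k)}\beta\Big)\le2\big(1+\ln(1+\alpha k)\big)\mathrm{OPT}+\sum_{x_e>k/\beta}c_e\ln\Big(1+\alpha\min\Big\{1,\frac k{x_e}\Big\}\Big).$$

*Proof.* By Lemma 2, any two paths of $\mathcal A$ that meet do so in a single subpath. A non-terminal of degree at least three in the used network is an end of such a subpath. So after suppressing the non-terminals of degree two, at most $3n^2$ vertices remain. This affects neither side of the inequality. Call the remaining edges *real*.

Next, double and shortcut the trees of an optimal forest. This gives *virtual* edges between terminals that connect every terminal pair. Each stands for a path of $G$, and their total length is at most $2\,\mathrm{OPT}$.

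Give real edges capacity $\min\{x_e,k\}$ and virtual edges capacity $k$. Apply Fact 19 in each component to get a random forest with $\mathbb E[L_e]\le\alpha w_e$.

Call a real edge *heavy* if $x_e\ge k$, and *light* otherwise. Each player keeps her heavy edges, replaces each light edge by its path in the forest, and removes cycles. Let $x'$ be the new load vector. The capacity of a light edge equals its old load. So $x'_e\le x_e+L_e$ on heavy edges, and $x'_e\le L_e$ on all others. Jensen's inequality gives
$$\mathbb E[H(x'_e)]-H(x_e)\le\ln\big(1+\alpha\min\{1,k/x_e\}\big)$$
for real edges, and $\mathbb E[H(x'_e)]\le1+\ln(1+\alpha k)$ for virtual edges.

For light edges we can say more. Suppose $e$ is in the forest and $L_e<k$. Then no heavy or virtual edge crosses its fundamental cut. So the cut separates no terminal pair, and $e$ is the only edge across it that the new paths can use. These paths are simple, so $x'_e=0$.

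It follows that $H(x'_e)\le L_eH(k)/k$ for every light edge. If $x_e\le k/\beta$, this gives $\mathbb E[H(x'_e)]\le\alpha H(k)/\beta$.

Finally, expand the virtual edges and remove cycles again. By subadditivity of $H$, the resulting state has potential at most $\sum c_eH(x'_e)$, summed over real and virtual edges. This is at least $\Phi(\mathcal A)$. Taking expectations proves the lemma. ∎

*Proof of Theorem 8.* Since $c(\mathcal A)\le H(n)\,\mathrm{OPT}$, we may assume that $n$ is large. Let $\beta=\lceil\ln^5n\rceil$. Then $1+\alpha\le\beta$ and $\alpha H(n\beta^9)/\beta\le1/2$. Define
$$\Phi_i=\sum_{x_e\le\beta^i}c_eH(x_e).$$
Choose $i\ge8$ to maximize $\Phi_i/i$. Either $i=8$ or $\beta^{i-1}<n$, so $k=\beta^{i+1}$ is at most $n\beta^9$. Apply Lemma 20 with this $k$.

- The left side is at least $\Phi_i/2$.
- The first term on the right is at most $2(i+3)\ln\beta\cdot\mathrm{OPT}$.
- The edges with $\beta^i<x_e\le\beta^{i+2}$ have total length at most $\Phi_{i+2}/(i\ln\beta)$. They contribute at most $\Phi_{i+2}/i\le(i+2)\Phi_i/i^2\le\Phi_i/4$.
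- The edges with $x_e>\beta^{i+2}$ contribute at most $(\alpha/\beta)\,c(\mathcal A)\le\mathrm{OPT}$.

Thus $\Phi_i\le4(2i+7)\ln\beta\cdot\mathrm{OPT}\le12\,i\ln\beta\cdot\mathrm{OPT}$. By the choice of $i$,
$$\Phi_j\le12\,j\ln\beta\cdot\mathrm{OPT}\qquad\text{for all }j\ge8.$$
The edges of load at most $\beta^8$ cost at most $\Phi_8\le96\ln\beta\cdot\mathrm{OPT}$. For $j=8,16,32,\dots$, the edges with load in $(\beta^j,\beta^{2j}]$ cost at most $\Phi_{2j}/(j\ln\beta)\le24\,\mathrm{OPT}$. Only $O(\log\log n)$ of these ranges are occupied, and $\ln\beta=O(\log\log n)$. ∎
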